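\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\CH{\mathrm{CH}}
\def\Pic{\mathrm{Pic}}
\def\Spec{\mathrm{Spec}}
\def\Tr{\mathrm{Tr}}
\def\Lie{\mathrm{Lie}}
\def\End{\mathrm{End}}
\def\PGL{\mathrm{PGL}}
\def\Sol{\mathrm{Sol}}
\def\dv{\mathrm{div}}
\def\dR{\mathrm{dR}}
\def\cris{\mathrm{cris}}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\C{\mathbf C}
\def\D{\mathbf D}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\cV{\mathcal V}
\def\cR{\mathcal R}
\def\cP{\mathcal P}
\def\ve{\varepsilon}
\def\ot{\otimes}
\def\lra{\longrightarrow}

\begin{document}

\title{Torsion zero-cycles on K3 surfaces over $p$-adic fields}
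\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow group of $0$-cycles on a K3 surface with good
reduction over a $p$-adic field has finite torsion subgroup. More
precisely, the boundary map from $\CH^2(X,1)$ to the Picard group of the
special fiber has finite cokernel, and the image of the $p$-adic regulator
spans the Bloch--Kato subspace $H^1_g$. The higher Chow cycles are obtained
by perturbing infinitesimally rigid configurations of curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, and $X$ a nonsingular projective
surface over $K$. By a method of S.~Bloch and the Merkurjev--Suslin theorem,
the $r$-torsion of $\CH_0(X)$ is finite for every integer $r\geq1$
(\cite{CSS}). For a long time the whole torsion subgroup was expected to be
finite. For surfaces of geometric genus zero, finiteness theorems were proved
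by Colliot-Th\'el\`ene, Raskind and Salberger (\cite{CR}, \cite{Sal}).

When the geometric genus is positive, the question is tied to the existence
of elements in the higher Chow group $\CH^2(X,1)$. Suppose that $X$ has good
reduction $Y$. The torsion prime to $p$ is governed by the boundary map
$$
\partial:\CH^2(X,1)\lra \Pic(Y),
$$
and the $p$-primary torsion by the $p$-adic regulator
\begin{equation}\label{reg}
\CH^2(X,1)\ot\Q_p\lra H^1(K,H^2(\bar X,\Q_p(2))).
\end{equation}
Raskind \cite{Ra} treated the torsion prime to $p$ when the Picard number
does not jump. After the work of Mildenhall \cite{Mi} and Flach \cite{Fl},
Spiess \cite{Sp} showed that $\partial$ has finite cokernel for a product of
two elliptic curves. Much less is known at $p$. Asakura and Sato \cite{AK}
found a particular elliptic K3 surface for which the whole torsion subgroup
is finite.

On the other hand, finiteness fails for surfaces of general type. Asakura and
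S.~Saito \cite{AS} constructed surfaces of degree $\geq5$ in $\mathbf P^3$
with good reduction and infinite $\ell$-primary torsion for $\ell\ne p$, and
Asakura \cite{As} gave a quintic with infinite $p$-primary torsion. This
leaves the surfaces with trivial canonical bundle as the borderline case.

\medskip

We settle this case for K3 surfaces with good reduction. There is no
restriction on $p$, on the ramification of $K$, on the Picard numbers or on
the height of the reduction.

\begin{theorem}\label{main}
Let $X$ be a K3 surface over $K$ which has a smooth projective model over the
ring of integers, with special fiber $Y$.
\begin{enumerate}
\item\label{main1} The boundary map $\partial:\CH^2(X,1)\to\Pic(Y)$ has finite
cokernel.
\item\label{main2} The image of the regulator \eqref{reg} is
$H^1_g(K,H^2(\bar X,\Q_p(2)))$.
\item\label{main3} The torsion subgroup of $\CH_0(X)$ is a finite $p$-group.
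\end{enumerate}
\end{theorem}

\begin{cor}\label{maincor}
The torsion subgroup of $\CH_0(X)$ is finite in the following cases.
\begin{enumerate}
\item $X$ is a K3 surface which acquires a smooth projective model over a
finite extension of $K$.
\item $X$ is an abelian surface with potentially good reduction, and $p\ne2$.
\end{enumerate}
\end{cor}

Here is the idea of the construction. Take nonsingular curves $C_i$ of genus
$g$ in a very ample linear system on $X$. A loop which passes from curve to
curve through intersection points defines a divisor of degree zero on each
$C_i$. If all these divisors are torsion in the Jacobians, we get an element of
$\CH^2(X,1)\ot\Q$. This imposes $g$ conditions for each curve, and on a K3
surface each curve moves with exactly $g$ parameters. A point common to three
of the curves gives an infinitesimal loop, and the derivative of its
Abel--Jacobi class is a quadratic form of rank one. If the triple points make
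the configuration infinitesimally rigid, a suitable sum of these forms is
nondegenerate, so that the implicit function theorem applies. A first order
deformation preserving sufficiently many triple points comes from a derivation
of the field of coefficients. We therefore obtain rigidity by taking
coefficients in a number field.

Some of the ingredients have well known predecessors. Higher Chow cycles on
curves which become reducible under specialization are used in \cite{Sp}, and
by Chen and Lewis \cite{CL} in their proof of the Hodge-$\mathcal D$-conjecture
for general complex K3 surfaces; Theorem \ref{main} \eqref{main1} is a
non-archimedean counterpart of their theorem. Our use of the implicit function
theorem is a $p$-adic form of the infinitesimal criterion for density of
torsion points of a section (cf.\ \cite{Vo}). The encoding of arithmetic by
collinearities goes back to von Staudt (cf.\ \cite{Mn}).

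\medskip

In \S2 we recall the relation between torsion cycles and Galois cohomology.
In \S3 we construct rigid configurations and prove an approximation theorem
(Theorem \ref{approx}), which needs no hypothesis on the reduction. In \S4 we
apply it to two kinds of loops and deduce the results above.

\par\medskip
\noindent{\bf Notation and Conventions}
\begin{enumerate}
\item $R$ is the ring of integers of $K$, $k$ its residue field, $G$ the
absolute Galois group of $K$, and $\Tr:K\to\Q_p$ the trace. For a $K$-scheme
$Z$ we put $\bar Z=Z\ot_K\bar K$. Galois cohomology is continuous cohomology.
\item Topological terms applied to sets of $K$-points refer to the $p$-adic
topology, unless we say ``Zariski''. Analytic means locally analytic.
\item $A[r]$ and $A\{\ell\}$ denote the $r$-torsion and the $\ell$-primary
torsion of an abelian group $A$. The prime $\ell$ may be equal to $p$.
\item Unless otherwise stated, $X$ is a K3 surface over $K$, $\sigma$ a nonzero
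$2$-form on it, and $L$ a very ample line bundle. The members of $|L|$ have
arithmetic genus $g=\dim|L|\geq3$.
\end{enumerate}

\section{Higher Chow groups and Galois cohomology}

\subsection{Bloch's exact sequence}
The group $M(X)=\CH^2(X,1)$ is the middle homology of the Gersten complex
$$
K_2(K(X))\lra\bigoplus_{C}K(C)^*\overset{\dv}{\lra}\bigoplus_x\Z ,
$$
and we write its elements as $\sum(C_i,f_i)$. Let $M(X,\Z/r)$ be the middle
homology of this complex tensored with $\Z/r$.

\begin{theorem}[Bloch, Merkurjev--Suslin; see \cite{CSS}]\label{bloch}
For a nonsingular projective surface $X$ over $K$ there is an exact sequence
$$
0\lra M(X)/r\lra M(X,\Z/r)\lra\CH_0(X)[r]\lra0 ,
$$
and the cycle map identifies the middle term with the kernel of
$H^3(X,\Z/r(2))\to H^3(K(X),\Z/r(2))$. In particular these groups are finite.
\end{theorem}

For a K3 surface the Hochschild--Serre spectral sequence gives
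$H^3(X,\Z/r(2))=H^1(K,H^2(\bar X,\Z/r(2)))$. The class of $L$ spans a direct
summand $\Q_\ell(1)$ of $H^2(\bar X,\Q_\ell(2))$. By Kummer theory,
$H^1(K,\Q_\ell(1))$ is spanned by the elements $(C,u)$ with $C\in|L|$ and
$u\in K^*$. We remove this summand, and put
$$
V_\ell=H^2(\bar X,\Q_\ell(2))/\Q_\ell(1).
$$
Let
$$
I_\ell\subset N_\ell\subset H^1(K,V_\ell)
$$
be the $\Q_\ell$-subspaces spanned by the images of $M(X)$ and of
$\varprojlim_mM(X,\Z/\ell^m)$, respectively. By Theorem \ref{bloch},
$N_\ell/I_\ell$ is the rational Tate module of the cofinitely generated group
$\CH_0(X)\{\ell\}$. Hence
\begin{equation}\label{criterion}
\CH_0(X)\{\ell\}\text{ is finite}\quad\Longleftrightarrow\quad I_\ell=N_\ell .
\end{equation}

\subsection{The boundary map}
In the rest of \S2, $X$ has a smooth projective model $\cX$ over $R$. Its
special fiber $Y$ is a K3 surface, and we put $\rho=\mathrm{rank}\,\Pic(Y)$.
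The map $\partial$ sends $\sum(C_i,f_i)$ to the sum of the vertical parts of the
divisors of the $f_i$ on the closures of the $C_i$ in $\cX$. The same formula
defines $M(X,\Z/r)\to\Pic(Y)/r$, and in the limit
$$
\partial:N_\ell\lra(\Pic(Y)\ot\Q_\ell)/\Q_\ell L_Y .
$$
Here $L_Y$ is the specialization of $L$. It is the boundary of $(C,u)$ for a
uniformizer $u$.

\begin{lemma}[cf.\ \cite{Ra}, \cite{Sp}]\label{primetop}
If $\partial:M(X)\to\Pic(Y)$ has finite cokernel, then $\CH_0(X)\{\ell\}=0$ for
every $\ell\neq p$.
\end{lemma}
\begin{proof}
Put $\Lambda=\Q_\ell/\Z_\ell$. By proper base change and the Weil conjectures,
$$
H^3(\cX,\Lambda(2))=H^1(k,H^2(Y_{\bar k},\Lambda(2)))=0.
$$
Therefore the residue map $H^3(X,\Lambda(2))\to H^2(Y,\Lambda(1))$ is injective.
A class which vanishes at the generic point of $X$ has a residue which vanishes
at the generic point of $Y$, that is, a residue in $\Pic(Y)\ot\Lambda$. Thus
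$M(X,\Lambda)=\varinjlim M(X,\Z/\ell^m)$ embeds in $\Lambda^\rho$. Its subgroup
$M(X)\ot\Lambda$ has corank at least $\rho$ by the hypothesis. So the two
groups are equal, and we conclude by Theorem \ref{bloch}.
\end{proof}

\subsection{The subspaces of Bloch and Kato}
For a de Rham representation $V$ of $G$, Bloch and Kato define subspaces
$H^1_e\subset H^1_g$ of $H^1(K,V)$, functorial in $V$. We use the following
facts (\cite{BK} \S3). The space $H^1_g$ is the kernel of the map to
$H^1(K,V\ot B_{\dR})$, and
\begin{gather}
H^1_e(K,V)\simeq\mathrm{Coker}\bigl(D_{\cris}(V)^{\varphi=1}\to
D_{\dR}(V)/F^0\bigr),\label{He}\\
\dim H^1_g/H^1_e=\dim D_{\cris}(V)^{\varphi=1}
+\dim D_{\cris}(V^*(1))^{\varphi=1}.\label{Hg}
\end{gather}

The first assertion below is of a known type (cf.\ \cite{LS}). We give a proof
which is valid for all $p$.

\begin{prop}\label{upper}
We have $N_p\subset H^1_g(K,V_p)$, and
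$\dim H^1_g(K,V_p)/H^1_e(K,V_p)\leq\rho-1$.
\end{prop}
\begin{proof}
For $V=V_p$ the first term on the right of \eqref{Hg} vanishes for reasons of
weight. The second is at most $\rho-1$, by \cite{KM} and the Tate conjecture
for $Y$. The latter is a theorem in every characteristic (\cite{MP},
\cite{KMP}, \cite{IIK}).

The Hodge--Tate decomposition of $V_p\ot\C_p$ involves only $\C_p(j)$ for
$j=0,1,2$, and the part with $j=0$ is $H^0(\Omega^2_X)\ot\C_p$. Since
$H^*(K,\C_p(j))=0$ for $j\ne0$ (\cite{Ta}), a class lies in $H^1_g$ as soon as
its image in $H^1(K,H^0(\Omega_X^2)\ot\C_p)$ is zero.

Let $O$ be the ring of integers of $\C_p$, and scale $\sigma$ so that it
generates $\Omega^2_{\cX/R}$. After multiplication by a fixed power of $p$, the
Hodge--Tate projection becomes a map $h:H^2(\bar X,\Z_p(2))\to O\sigma$ which
is induced by a map of Zariski sheaves on the formal completion of $\cX_O$
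(\cite{BMS} Theorem 8.3). Thus, for every $m$ and every affine open set
$\mathcal U\subset\cX$ meeting $Y$, with generic fiber $U$, there is a
$G$-equivariant map
$$
H^2(\bar U,\Z/p^m(2))\lra\Gamma(\mathcal U,\Omega^2_{\cX/R})\ot_RO/p^m
$$
compatible with $h$.

Let $\xi\in\varprojlim M(X,\Z/p^m)$. For given $m$, choose $\mathcal U$ so that
the class of $\xi$ modulo $p^m$ vanishes on $U$. The $R/p^m$-module
$\Gamma(\mathcal U,\Omega^2_{\cX/R})/p^m$ is flat, hence free, and $\sigma$
spans a direct summand of it. It follows that $h(\xi)\in H^1(K,O\sigma)$ is
divisible by $p^m$. The image of $H^1(K,O)$ in $H^1(K,\C_p)\simeq K$ is bounded,
by the continuity of Tate's normalized trace. As $m$ is arbitrary, $h(\xi)$
vanishes in $H^1(K,\C_p\sigma)$.
\end{proof}

\section{Configurations of curves}

In this section we make no assumption on the reduction of $X$.

\subsection{The class of a loop}
\begin{definition}
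A {\it diagram of curves} $Z$ consists of a finite oriented graph $\Gamma$, a
nonsingular curve $C_i\in|L|(K)$ for each vertex $i$, and for each edge $e$
from $i$ to $j$ a $K$-point $x_e$ at which $C_i$ and $C_j$ meet transversally.
\end{definition}

Different vertices may carry the same curve, and different edges the same
point. We call an element $n=\sum n_ee$ of $H_1(\Gamma)$ a {\it loop}, and put
$$
D_i(n)=\sum_{e\text{ from }i}n_ex_e-\sum_{e\text{ to }i}n_ex_e .
$$
These are divisors of degree zero on the $C_i$, whose sum on $X$ is zero. Their
classes define a homomorphism
$$
a:H_1(\Gamma,\Z)\lra J(K),\qquad J=\prod_i\mathrm{Jac}(C_i).
$$

We regard $Z$ as the semi-simplicial scheme
$\coprod_e\Spec K\rightrightarrows\coprod_iC_i$ over $X$. There are exact
sequences of $G$-modules
\begin{gather}
0\lra T_\ell J\lra H_1(\bar Z,\Z_\ell)\lra H_1(\Gamma,\Z_\ell)\lra0,
\label{seq1}\\
0\lra H^2(\bar X,\Z_\ell(2))/\Z_\ell(1)\lra H_2(\bar X,\bar Z;\Z_\ell)\lra
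H_1(\bar Z,\Z_\ell)\lra0 .\label{seq2}
\end{gather}
Up to sign, the connecting map of \eqref{seq1} is $a$ followed by the Kummer
map. Since $J(K)$ has finite torsion, $(T_\ell J)^G=0$. Hence
$H_1(\bar Z,\Q_\ell)^G$ is identified with the space
$$
\cR_\ell=\begin{cases}
H_1(\Gamma,\Q_\ell)&(\ell\ne p),\\
\ker\bigl(\log a:H_1(\Gamma,\Q_p)\to\Lie J\bigr)&(\ell=p).
\end{cases}
$$
The connecting map of \eqref{seq2} gives
$$
c_\ell:\cR_\ell\lra H^1(K,V_\ell).
$$
The class $c_\ell(n)$ does not change when the diagram is enlarged.

\begin{lemma}\label{compat}
Every $n\in\cR_\ell$ has a nonzero integer multiple
$n'\in H_1(\Gamma,\Z_\ell)$ for which there are
$f_i\in\varprojlim K(C_i)^*/\ell^m$ with $\dv f_i=D_i(n')$. For any such $f_i$,
the class of $\sum(C_i,f_i)$ in $N_\ell$ is $\pm c_\ell(n')$. In particular, if
$n\in H_1(\Gamma,\Z)$ and $a(n)$ is torsion, then $c_\ell(n)\in I_\ell$.
\end{lemma}
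\begin{proof}
Choose $n'$ with $a(n')=0$ in $\varprojlim J(K)/\ell^m$. For each $m$ the
possible $f_i$ modulo $\ell^m$ form a finite nonempty set, so the $f_i$ exist.
Let $B=\bigcup C_i\subset X$. By Kummer theory and purity, the cycle class of
$\sum(C_i,f_i)$ comes from $H^3_B(X,\Z_\ell(2))$. Its image in
$H^3_{\bar B}(\bar X,\Q_\ell(2))=H_1(\bar B,\Q_\ell)$ is $G$-invariant, and has
the same residues along the branches of $B$ as the invariant lifting of $n'$.
The difference is an invariant of the Tate module of the Jacobian of the
normalization of $B$, and so is zero. The assertion is now the usual
description of the Hochschild--Serre class of a class with supports as an
extension class (cf.\ \cite{Ja} \S9).
\end{proof}

Fix $\Gamma$. The diagrams with graph $\Gamma$ are the $K$-points of a
nonsingular variety $\cV$, \'etale over $\prod_i|L|$. We write $a(n,v)$,
$c_\ell(n,v)$ and so on, to show the dependence on $v\in\cV(K)$.

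\begin{lemma}\label{cont}
Suppose that $v_j\to v$ in $\cV(K)$ and $n_j\to n$ in $H_1(\Gamma,\Z_\ell)$,
where $n_j\in\cR_\ell(v_j)$ and $n\in\cR_\ell(v)$. Then
$c_\ell(n_j,v_j)\to c_\ell(n,v)$.
\end{lemma}
\begin{proof}
Let $\ell^t$ kill $J_v(K)\{\ell\}$, and let $m>t$. Modulo $\ell^m$, the
sequences \eqref{seq1} and \eqref{seq2} are the fibers of exact sequences of
finite locally constant sheaves on $\cV$. On an \'etale neighborhood of $v$
with residue field $K$, these are isomorphic to the pull-backs of their fibers
at $v$. By the inverse function theorem, $v_j$ lifts to this neighborhood for
$j\gg0$. So the sequences modulo $\ell^m$ at $v_j$ and at $v$ are
$G$-isomorphic, by an isomorphism which is the identity on the terms coming
from $X$ and $\Gamma$.

In particular $\ell^t$ kills $J_{v_j}(K)[\ell^m]$. Hence it kills
$J_{v_j}(K)\{\ell\}$, which is the torsion subgroup of $H^1(K,T_\ell J_{v_j})$.
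Therefore $\ell^tn_j$ and $\ell^tn$ have integral invariant liftings in
\eqref{seq1}. For $j\gg0$, their reductions modulo $\ell^m$ differ by an element
of $J_v(K)[\ell^m]$. Thus $\ell^{2t}c_\ell(n_j,v_j)$ and $\ell^{2t}c_\ell(n,v)$
come from integral classes which are congruent modulo $\ell^m$.
\end{proof}

\subsection{Rigid curves}
Let $(C_i)$ be a finite family of nonsingular members of $|L|$, with normal
bundles $\mathcal N_i$. Its first order deformations form the space
$T=\bigoplus H^0(\mathcal N_i)$. A {\it triple point} $\tau=(i,j,k;x)$ is a
geometric point $x$ of $C_i\cap C_j\cap C_k$ at which these three curves are
pairwise transversal. It defines, up to a scalar, a linear form
$$
\lambda_\tau:T\ot\bar K\lra\mathrm{Coker}\bigl(T_xX\to
\mathcal N_{i,x}\oplus\mathcal N_{j,x}\oplus\mathcal N_{k,x}\bigr)\simeq\bar K,
$$
whose kernel consists of the deformations preserving the triple point. If the
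equations are scaled so that $ds_i+ds_j+ds_k=0$ at $x$, then the value of
$\lambda_\tau$ on the deformation $(s_i+\ve\dot s_i)$ is
\begin{equation}\label{lambda}
(\dot s_i+\dot s_j+\dot s_k)(x).
\end{equation}

\begin{definition}
The family $(C_i)$ is a {\it rigid configuration} if the forms $\lambda_\tau$
have no common nonzero zero. A curve is {\it rigid} if it belongs to a rigid
configuration.
\end{definition}

\begin{prop}\label{dense}
Every nonsingular $C\in|L|(K)$ with $C(K)\ne\emptyset$ is a limit of rigid
curves in $|L|(K)$.
\end{prop}

Put $W=H^0(X,L)$, so that $|L|$ is the space of lines in $W$. Choose an
algebraic integer $\alpha\in K$ with $K=\Q_p(\alpha)$. Let $d$ be the degree of
its minimal polynomial $f$ over $\Q$, and $b$ the largest absolute value of a
coefficient of $f$. Put
$$
A=\Bigl\{\sum_{i=0}^dm_i\alpha^i\ ;\ m_i\in\Z,\ |m_i|\leq b\Bigr\}.
$$
Suppose that $\delta:A\to\bar K$ satisfies the sum rule and the product rule of
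a derivation whenever the sum or the product lies in $A$. Then
$\delta(\sum m_i\alpha^i)=(\sum im_i\alpha^{i-1})\delta\alpha$. In particular
$f'(\alpha)\delta\alpha=0$, and therefore $\delta=0$.

For a basis $e_0,\dots,e_g$ of $W$, let $S_0\subset|L|$ be the finite set of
points $[\sum a_ie_i]$ with $a_i\in A$, not all zero.

\begin{lemma}\label{staudt}
A lifting of the points of $S_0$ to $|L|(\bar K[\ve])$, $\ve^2=0$, which
preserves collinearity of triples is induced by an element of
$\PGL(W)(\bar K[\ve])$.
\end{lemma}
\begin{proof}
We may assume that the $[e_i]$ and $[\sum e_i]$ do not move. A point with at
least two nonzero coordinates is collinear with $[e_i]$ and with the point
obtained by deleting its $i$-th coordinate. By induction on the number of
nonzero coordinates, the lifting preserves the vanishing of coordinates and
commutes with deleting them. In particular the points $[e_i+e_j]$ do not move.

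For $a\in A$, write the lifting of $[e_i+ae_j]$ as $[e_i+\phi_{ij}(a)e_j]$. For
distinct $i,j,k$, the points $[e_i+e_k+ae_j]$ and $[e_i+ae_j+ae_k]$ show that
$\phi_{ij}=\phi_{kj}$ and $\phi_{ij}=\phi_{ik}$. So all $\phi_{ij}$ are equal to
one map $\phi$. For $a,a'\neq0$, the point $[e_k+ae_i+a'e_j]$ shows that
$[ae_i+a'e_j]$ lifts to $[\phi(a)e_i+\phi(a')e_j]$. Hence $[\sum a_ie_i]$ lifts
to $[\sum\phi(a_i)e_i]$.

If $aa'\in A$, the equality $[ae_0+aa'e_1]=[e_0+a'e_1]$ gives
$\phi(aa')=\phi(a)\phi(a')$. If $a+a'\in A$, the collinear points
$$
[e_0+ae_2],\qquad[e_1+a'e_2],\qquad[e_0+e_1+(a+a')e_2]
$$
give $\phi(a+a')=\phi(a)+\phi(a')$. Writing $\phi(a)=a+\ve\delta a$, we obtain
$\delta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Call a point of $|L|$ {\it good} if the curve is nonsingular, and a line in
$|L|$ {\it good} if its base scheme is finite and reduced. By Bertini's theorem,
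a general line through a good point is good.

Let three distinct good points lie on a good line, with equations satisfying
$s_1+s_2+s_3=0$. Every base point of the line is a triple point. If
$\dot s_1+\dot s_2+\dot s_3$ vanishes at all base points, then it is a
combination of $s_1$ and $s_2$, by the Koszul complex and $H^1(X,L^{-1})=0$. By
\eqref{lambda}, a deformation killed by the $\lambda_\tau$ therefore preserves
collinearity on good lines.

\smallskip
{\it Step 1. Choice of a basis.}
Let $e_0$ be an equation of $C$. We regard the span of $e_1,\dots,e_g$ as the
hyperplane at infinity, and identify $a\in K^g$ with $[e_0+\sum a_ie_i]$. Let
$\Pi$ be the finite set of points at infinity of the affine lines joining two
points of $S_0$. It contains the points of $S_0$ at infinity. For general
$e_1,\dots,e_g$, the points of $\Pi$, the lines joining two of them, and the
lines joining them to $[e_0]$ are good.

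Let $\mathcal B=\Z_p[\alpha]^g$. This is a compact open neighborhood of $C$ in
$|L|(K)$, in which $\mathcal B_0=\Z[\alpha]^g$ is dense. Now multiply
$e_1,\dots,e_g$ by the same high power of $p$. This does not change $\Pi$, and it
moves $\mathcal B$ and the affine points of $S_0$ close to $[e_0]$. Hence we may
assume that all these affine points are good, and that all lines joining them
to $\Pi$ are good. By compactness, all the points and lines mentioned remain
good after applying any element of a sufficiently small neighborhood
$\mathcal G$ of $1$ in $\PGL(W)(K)$.

\smallskip
{\it Step 2. Construction of the points of $\mathcal B_0$.}
Starting from $A^g\subset S_0$, let us adjoin points of $\mathcal B_0$ one at a
time. We allow a point which is the intersection of two distinct lines, each of
which joins an earlier point of $\mathcal B_0$ to one of the points $[e_i]$,
$[e_i\pm e_j]$ at infinity. We claim that every point of $\mathcal B_0$ can be
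reached.

Let $u_i\in K^g$ be the unit vectors, and $\Lambda$ the set of
$m\in\Z[\alpha]$ such that $mu_1$ can be reached. From $mu_1$ we reach $mu_i$ by
moving to the $i$-th axis in the direction $u_i-u_1$. By means of parallels to
the axes we then reach all of $\Lambda^g$. For $m,m'\in\Lambda$, the lines through
$mu_1+m'u_2$ with directions $u_1\mp u_2$ meet the first axis at
$(m\pm m')u_1$. So $\Lambda$ is a group containing $A$, which proves the claim.

Thus every finite subset of $\mathcal B_0$ lies in a finite set $S$ obtained from
$S_0$ by this procedure. Let $\gamma\in\mathcal G$. By Step 1 and Lemma
\ref{staudt}, every deformation of the family $\gamma S$ killed by all the
$\lambda_\tau$ has the form
\begin{equation}\label{proj}
\dot s=\xi s,\qquad\xi\in\End(W)\ot\bar K.
\end{equation}

\smallskip
{\it Step 3. Removing the projective deformations.}
Let $x\in X(K)$ be close to a point of $C(K)$, and let $t\in W$ vanish to order
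at least two at $x$. There are three members of $\mathcal B$ through $x$,
pairwise transversal there, with $s_1+s_2+s_3=0$. Add a small nonzero multiple
of $t$ to $s_3$. We still have a triple point at $x$. By \eqref{lambda}, its
linear form restricted to the deformations \eqref{proj} is a nonzero multiple of
$\xi\mapsto(\xi t)(x)$.

If $\xi$ is killed by all these forms, the vector field which it defines on the
projective space containing $X$ is tangent to $X$ at a Zariski dense set of
points. It vanishes on $X$, because $H^0(X,T_X)=0$. As $X$ is irreducible and
spans the projective space, $\xi$ is a scalar. Hence we can choose
$r=\dim\PGL(W)$ triples in $\mathcal B$, each with a triple point, whose linear
forms are a basis of the cotangent space of $\PGL(W)$ at $1$.

The persistence of a triple point is expressed by one analytic equation, with
differential $\lambda_\tau$. Replace the $3r$ curves by sufficiently close
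members of $\mathcal B_0$. By the implicit function theorem, there is
$\gamma\in\mathcal G$ such that their translates by $\gamma$ have $r$ triple
points again, and the linear forms of these are still a basis. Take $S$ as in
Step 2, containing the $3r$ chosen members of $\mathcal B_0$. Then $\gamma S$ is a
rigid configuration. It contains $\gamma C$, and $\mathcal G$ can be taken
arbitrarily small.
\end{proof}

\subsection{The approximation theorem}
Contraction with $\sigma$ identifies $\mathcal N_i$ with $\Omega^1_{C_i}$, and
hence $\Lie J$ with $T^*$. Suppose that a triple point $\tau=(i,j,k;x)$ is
rational over $K$, and that the diagram $v_0\in\cV(K)$ contains edges $i\to j$,
$j\to k$, $k\to i$, all carrying the point $x$. Let $n_\tau$ be their sum. Then
$a(n_\tau,v_0)=0$, and the derivative of $v\mapsto\log a(n_\tau,v)$ at $v_0$ is
a bilinear form $Q_\tau$ on $T$.

\begin{lemma}\label{hessian}
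$Q_\tau$ is a nonzero multiple of $\lambda_\tau\ot\lambda_\tau$.
\end{lemma}
\begin{proof}
For $w\in T$, let $\dot x_{ij},\dot x_{jk},\dot x_{ki}\in T_xX$ be the velocities
of the three intersection points. For $w'\in T$, lift the values of
$w'_i,w'_j,w'_k$ at $x$ to $T_xX$. Then
$$
Q_\tau(w,w')=\sigma(w'_i,\dot x_{ij}-\dot x_{ki})
+\sigma(w'_j,\dot x_{jk}-\dot x_{ij})+\sigma(w'_k,\dot x_{ki}-\dot x_{jk}).
$$
If $\lambda_\tau(w)=0$, the three velocities are equal. If $\lambda_\tau(w')=0$,
the three liftings can be taken equal. In both cases the sum vanishes, so
$Q_\tau$ is a multiple of $\lambda_\tau\ot\lambda_\tau$. Now take $w=w'$ with
$w_i(x)\ne0$ and $w_j=w_k=0$. Then $\dot x_{ij}$ and $\dot x_{ki}$ are nonzero
vectors tangent to $C_j$ and $C_k$, respectively. Their difference is a nonzero
vector tangent to $C_i$, and hence $Q_\tau(w,w)\neq0$.
\end{proof}

\begin{theorem}\label{approx}
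If all curves of a diagram are rigid, then $c_\ell(\cR_\ell)\subset I_\ell$ for
every prime $\ell$.
\end{theorem}
\begin{proof}
Since corestriction is compatible with the norm on higher Chow groups, we may
replace $K$ by a finite extension. For each vertex, adjoin to the diagram a
rigid configuration containing its curve, using new vertices for the other
curves. The resulting family is a rigid configuration. Choose triple points
whose forms $\lambda_\tau$ are a basis of $T^*\ot\bar K$. Extend $K$ so that
everything is rational, and adjoin three edges for each of these triple points.
Let $v_0\in\cV(K)$ be the enlarged diagram, and put $n_1=\sum n_\tau$.

Trivialize $\Lie J$ near $v_0$, and put
$$
\Theta(n,v)=\log a(n,v)\in T^* .
$$
This is $K$-analytic in $v$, and we extend it linearly to $n\in H_1(\Gamma,K)$.
We have $\Theta(n_1,v_0)=0$. By Lemma \ref{hessian}, the derivative of $\Theta$
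with respect to $v$ is invertible at $(n_1,v_0)$. So there are a neighborhood
$\mathcal U$ of $n_1$ in $H_1(\Gamma,\Z_p)$ and a continuous map
$v:\mathcal U\to\cV(K)$ such that $v(n)$ is the unique solution of
$\Theta(n,v)=0$ in a fixed neighborhood of $v_0$. If $n\in\mathcal U$ has
coefficients in $\Z$, then $a(n,v(n))$ is torsion. By Lemma \ref{compat},
\begin{equation}\label{inI}
c_\ell(n,v(n))\in I_\ell\qquad\text{for }n\in\mathcal U\cap H_1(\Gamma,\Z).
\end{equation}

Let $n_0\in\cR_\ell(v_0)$. After multiplying it by a power of $\ell$, we may
assume that $n_0\in H_1(\Gamma,\Z_\ell)$, and that $n_1+n_0\in\mathcal U$ if
$\ell=p$. Choose $n^{(j)}\in\mathcal U\cap H_1(\Gamma,\Z)$ converging
$\ell$-adically to $n_1+n_0$. If $\ell\ne p$, we also require that they converge
$p$-adically to $n_1$. In either case $v(n^{(j)})\to v_0$; for $\ell=p$ this is
because $\Theta(n_1+n_0,v_0)=0$. By \eqref{inI} and Lemma \ref{cont}, the closed
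subspace $I_\ell$ contains $c_\ell(n_1+n_0,v_0)$. It also contains
$c_\ell(n_1,v_0)$, and hence $c_\ell(n_0,v_0)$.
\end{proof}

\section{Algebraic cycles on K3 surfaces with good reduction}

Let $\cX$, $Y$ and $\rho$ be as in \S2. By a norm argument, it is enough to
prove Theorem \ref{main} \eqref{main1} and \eqref{main2} over a finite extension
of $K$. We may thus assume that $\Pic(Y)=\Pic(Y_{\bar k})$, and that the finitely
many curves and points on $Y$ chosen below are defined over $k$. Fix very ample
classes $A_1,\dots,A_\rho$ spanning $\Pic(Y)\ot\Q$. We take for $L$ a power of a
relatively very ample line bundle on $\cX$, so high that all $L_Y-A_j$ are very
ample and
\begin{equation}\label{vanish}
H^1(Y,L_Y)=0,\qquad H^1(X,\Omega^1_X\ot L^{-1})=0 .
\end{equation}
The liftings of a member of $|L_Y|(k)$ then form a nonempty compact open subset
of $|L|(K)$.

\subsection{Loops through a reducible curve}
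\begin{prop}\label{boundary}
The map $\partial:M(X)\to\Pic(Y)$ has finite cokernel.
\end{prop}
\begin{proof}
Fix a prime $\ell\ne p$. It suffices to show that each $A_j$ lies in
$\partial(I_\ell)$ modulo $L_Y$. Choose nonsingular curves $A\in|A_j|$,
$B\in|L_Y-A_j|$ and $E\in|L_Y|$ whose union has normal crossings, and points of
$A\cap E$ and of $B\cap E$. Every lifting of $A+B$ or of $E$ has a $K$-point by
Hensel's lemma. By Proposition \ref{dense} there are rigid liftings $C_1$ of
$A+B$ and $C_2$ of $E$. The two chosen points lift to transversal intersection
points of $C_1$ and $C_2$. This is a diagram with two vertices and two edges. Let
$n$ generate $H_1(\Gamma,\Z)$. By Theorem \ref{approx}, $c_\ell(n)\in I_\ell$.

Let $\mathcal C_i$ be the minimal resolution of the closure of $C_i$ in $\cX$, and
$\Delta_i$ the closure of $D_i(n)$ in $\mathcal C_i$. The special fiber of
$\mathcal C_2$ is $E$. That of $\mathcal C_1$ consists of $A$, $B$ and curves which
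are contracted in $\cX$. There are an integer $N>0$ and a vertical divisor $\Phi$
on $\mathcal C_1$ such that $N\Delta_1+\Phi$ has degree zero on each component of
the special fiber. As $\Delta_1\cdot A=\pm1$, the divisor $\Phi$ is not a multiple
of the fiber. If $\phi_A,\phi_B$ are the coefficients of $A,B$ in $\Phi$, then
$$
0>\Phi^2=-N\Delta_1\cdot\Phi=\mp N(\phi_A-\phi_B).
$$

Since $k$ is finite, we may replace $(N,\Phi)$ by a multiple so that the line
bundles of $N\Delta_1+\Phi$ and $N\Delta_2$ are trivial on the special fibers.
They then lie in pro-$p$ subgroups of the groups $\Pic(\mathcal C_i)$, and are
divisible by every power of $\ell$. Hence there are
$f_i\in\varprojlim K(C_i)^*/\ell^m$ whose divisors on $\mathcal C_1$ and
$\mathcal C_2$ are $N\Delta_1+\Phi$ and $N\Delta_2$. By Lemma \ref{compat},
$$
\pm N\,\partial c_\ell(n)=\phi_AA+\phi_BB\equiv(\phi_A-\phi_B)A_j\pmod{L_Y},
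$$
and $\phi_A\neq\phi_B$.
\end{proof}

\subsection{Loops in a residue disc}
Choose two nonsingular members of $|L_Y|$ meeting transversally at a point
$y\in Y(k)$. Let $\Sigma_1,\Sigma_2\subset|L|(K)$ be their sets of liftings, and
$\Sigma=\Sigma_1\cup\Sigma_2$. Let $\D$ be the residue disc of $y$, an open
polydisc of dimension two. For $C\in\Sigma$, the intersection $C\cap\D$ is an
open disc. Two curves $C\in\Sigma_1$ and $C'\in\Sigma_2$ meet in exactly one point
$x(C,C')$ of $\D$, and this is a transversal intersection rational over $K$.

A subset $S\subset\Sigma$ meeting both $\Sigma_1$ and $\Sigma_2$ is thus the set
of vertices of a complete bipartite graph $\Gamma_S$, whose edges carry the points
$x(C,C')$. If $S$ is finite, we obtain a diagram $Z_S$, and we put
$$
H_S=H_2(\bar X,\bar Z_S;\Q_p),\qquad E_S=F^1H^2_{\dR}(X,Z_S).
$$
The pair $(X,Z_S)$ extends to a diagram of smooth projective $R$-schemes. By the
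crystalline comparison theorem, which holds functorially at the level of
complexes (\cite{Be}), $H_S$ is crystalline, and $D_{\cris}(H_S)$ is dual to the
relative crystalline cohomology of the special fiber. In particular
$D_{\dR}(H_S)/F^0$ is the $K$-dual $E_S^*$ of $E_S$.

Let us describe $E_S$ by cocycles. Take a finite affine open covering $\{U_\mu\}$
of $X$, in which $U_0$ is the generic fiber of an affine neighborhood of $y$ in
$\cX$. A class in $F^1H^2_{\dR}(X)$ is represented by a cocycle
$\eta=(\eta_\mu,\eta_{\mu\nu})$ of $2$-forms and $1$-forms, with
$d\eta_{\mu\nu}=\eta_\nu-\eta_\mu$. Fix a $K$-vector space $\mathcal E$ of such
cocycles, containing $(\sigma,0)$, which maps isomorphically onto the orthogonal
complement of $L$ in $F^1H^2_{\dR}(X)$. A {\it trivialization} $\theta_C$ of
$\eta$ on $C$ is a family of $1$-forms $\theta_{C,\mu}$ on the $C\cap U_\mu$ with
$$
\theta_{C,\nu}-\theta_{C,\mu}=\eta_{\mu\nu}|_C .
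$$
For $\eta\in\mathcal E$, the trivializations on $C$ form a torsor under
$H^0(\Omega^1_C)$. Since $H^0(\Omega^1_X)=0$, the space $E_S$ consists of the
families $(\eta,(\theta_C)_{C\in S})$ with $\eta\in\mathcal E$.

For such a family, choose an analytic $1$-form $\vartheta$ on $\D$ with
$d\vartheta=\eta_0$. For $n\in H_1(\Gamma_S,\Q_p)$ put
\begin{equation}\label{period}
\Lambda_n(\eta,\theta)=\sum_{C\in S}\int_{D_C(n)}(\theta_{C,0}-\vartheta)\in K,
\end{equation}
where the integrals are computed by power series on the discs $C\cap\D$. The sum
does not depend on $\vartheta$.

\begin{lemma}\label{frob}
$\Lambda_n$ lies in the image of $D_{\cris}(H_S)^{\varphi=1}\to E_S^*$.
\end{lemma}
\begin{proof}
All the curves pass through $y$ in the special fiber, and all the points
$x(C,C')$ reduce to $y$. Thus the pair $(y,\Gamma_S)$, where $\Gamma_S$ is
regarded as a semi-simplicial set of $k$-points, maps to the special fiber of
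$(X,Z_S)$. Pull-back gives a Frobenius equivariant map from relative crystalline
cohomology in degree two to $H^1(\Gamma_S,K_0)$, where $K_0$ is the maximal
unramified subfield of $K$. Evaluation on $n$ therefore defines an element of
$D_{\cris}(H_S)^{\varphi=1}$. Under the comparison with rigid cohomology
(\cite{Ber}), the pull-back is the restriction of de Rham complexes to the tubes
of $y$, which are $\D$, the discs $C\cap\D$, and the points $x(C,C')$. By the
Poincar\'e lemma on these tubes, the resulting functional on $E_S$ is
\eqref{period}, up to sign.
\end{proof}

We shall find $S$ for which the $\Lambda_n$ span $E_S^*$ over $\Q_p$. For any
$S$, finite or not, let $\Sol(S)$ be the $\Q_p$-vector space of the families
$(\eta,(\theta_C)_{C\in S})$ such that $\Tr\,\Lambda_n(\eta,\theta)=0$ for all
loops $n$. Equivalently, there are functions
$$
h_C=\Tr\int(\theta_{C,0}-\vartheta)+\text{constant}:\ (C\cap\D)(K)\lra\Q_p
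$$
such that $h_C=h_{C'}$ at $x(C,C')$ for every edge.

The $\Q_p$-linear map which sends $(\omega,b)\in H^0(\Omega^1_C)\oplus\Q_p$ to the
function $b+\Tr\int\omega$ on $(C\cap\D)(K)$ is injective. So there are
$g[K:\Q_p]+1$ points such that evaluation at them is an isomorphism. We say that
$g[K:\Q_p]+1$ curves $C'_j$, taken from the part of $\Sigma$ not containing $C$,
{\it control} $C$ if the points $x(C,C'_j)$ have this property. Members of both
$\Sigma_1$ and $\Sigma_2$ pass through any $x\in\D(K)$, and they can be chosen to
depend analytically on $x$. Hence every $C$ has controlling curves. They also
control all members of $\Sigma$ close to $C$.

\begin{prop}\label{hartogs}
$\Sol(\Sigma)=0$.
\end{prop}
\begin{proof}
Let $(\eta,\theta)\in\Sol(\Sigma)$. The $h_C$ are the restrictions of one function
$h:\D(K)\to\Q_p$.

\smallskip
{\it Step 1. Analyticity.}
Let the $C'_j$ control $C_0$. For $C$ close to $C_0$, the pair $(\theta_C,h_C)$ is
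the unique solution of the system
$$
h_C(x(C,C'_j))=h_{C'_j}(x(C,C'_j)).
$$
This is an invertible system of $\Q_p$-affine equations whose coefficients are
$\Q_p$-analytic in $C$. Hence $(\theta_C,h_C)$ depends $\Q_p$-analytically on $C$,
and $h$ is $\Q_p$-analytic. For $x\in\D(K)$, let $\psi(x)$ be the unique
$K$-linear form on $T_xX$ with
\begin{equation}\label{psi}
\Tr\,\psi=dh+\Tr\,\vartheta .
\end{equation}
For every $C\in\Sigma$ through $x$, the restriction of $\psi(x)$ to $T_xC$ is
$\theta_{C,0}(x)$.

\smallskip
{\it Step 2. Algebraicity along a curve.}
Let $\cP\to X$ be the torsor under $\Omega^1_X$ defined by $(\eta_{\mu\nu})$. It is
trivialized over $U_0$, so that $\psi(x)\in\cP_x$. Fix $C\in\Sigma$, with normal
bundle $\mathcal N$. We claim that $\psi$, restricted to $(C\cap\D)(K)$, extends
to an algebraic section of $\cP|_C$.

Let $\widetilde T$ be the $K$-vector space of first order deformations
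$(C_\ve,\theta_\ve)$ of the pair $(C,\theta_C)$, with $\eta$ fixed. By Step 1, the
derivative of $C\mapsto\theta_C$ is a $\Q_p$-linear section $t$ of the projection
$\widetilde T\to H^0(\mathcal N)$. Let $(b_i)$ and $(b_i^\vee)$ be dual bases of $K$
for the trace form. Then
$$
t'(w)=\sum_ib_i\,t(b_i^\vee w)
$$
is a $K$-linear section of the same projection.

Let $x\in C$, and let $w\in H^0(\mathcal N)$ vanish at $x$. A deformation
$(C_\ve,\theta_\ve)$ above $w$ passes through $x$, with a tangent line spanned by
a vector $u+\ve u'$. Say that an element of $\cP_x$ is {\it compatible} with the
deformation if it restricts to $\theta_\ve(x)$ on this line. If $x$ is a simple
zero of $w$, then $u$ and $u'$ are independent. In that case there is exactly one
element $\Psi(x,w)\in\cP_x$ compatible with $t'(w)$. So $\Psi$ is a morphism to
$\cP|_C$ from the variety of pairs $(x,w)$ such that $x$ is a simple zero of $w$.
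As $\mathcal N$ is very ample, this variety is an open subset of a vector bundle
over $C$, and it meets every fiber.

Now let $x\in(C\cap\D)(K)$. The deformations passing through $x$ with which
$\psi(x)$ is compatible form a $K$-subspace of $\widetilde T$. Differentiating the
last assertion of Step 1 along the members of $\Sigma$ through $x$, we see that
this subspace contains $t(w)$ for every $w$ vanishing at $x$. It then contains
$t'(w)$ as well. Hence $\Psi(x,w)=\psi(x)$. These points $x$ are Zariski dense in
$C$, so $\Psi$ is independent of $w$ and descends to the required section.

\smallskip
{\it Step 3. Conclusion.}
By \eqref{vanish}, the map $H^1(X,\Omega^1_X)\to H^1(C,\Omega^1_X|_C)$ is
injective. Step 2 thus shows that the class of $\eta$ lies in $F^2$, that is,
$\eta=(b\sigma,0)$ with $b\in K$. In particular $\cP=\Omega^1_X$. Again by
\eqref{vanish}, $H^0(C,\Omega^1_X|_C)=0$. Applying Step 2 to all $C$, we obtain
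$\psi=0$. Hence all $\theta_C$ vanish. Finally, the exterior derivative of
\eqref{psi} gives $\Tr(b\sigma)=0$ on $\D(K)$, and so $b=0$.
\end{proof}

\begin{prop}\label{exp}
$H^1_e(K,V_p)$ is contained in $I_p$, and it is killed by $\partial$.
\end{prop}
\begin{proof}
By compactness there is a finite set $S_1\subset\Sigma$ which contains
controlling curves for every member of $\Sigma$. For $S\supset S_1$, the
restriction map $\Sol(S)\to\Sol(S_1)$ is injective. Indeed, for an element of the
kernel we can take $\vartheta=0$. The functions $h_{C'}$ with $C'\in S_1$ are then
equal to one constant, and this forces $\theta_C=0$ for every $C\in S$.

As $S$ runs over the finite sets containing $S_1$, the $\Sol(S)$ form a decreasing
filtered family of subspaces of the finite dimensional space $\Sol(S_1)$. Their
intersection is $\Sol(\Sigma)$. By Proposition \ref{hartogs}, $\Sol(S)=0$ for some
finite $S$. This says that the linear map
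$$
\Tr\,\Lambda:E_S\lra H^1(\Gamma_S,\Q_p)
$$
is injective. The map depends continuously on the members of $S$, so it remains
injective when they are moved slightly. By Proposition \ref{dense}, we may
therefore assume that all of them are rigid.

Dually, the $\Lambda_n$ span $E_S^*$ over $\Q_p$. By Lemma \ref{frob} and
\eqref{He}, $H^1_e(K,H_S)=0$. So $H^1_e(K,V_p)$ maps to zero in $H^1(K,H_S)$, and
\eqref{seq2} shows that it is contained in $c_p(\cR_p)$. By Theorem \ref{approx},
$c_p(\cR_p)\subset I_p$. By Lemma \ref{compat}, $c_p(\cR_p)$ is spanned by classes
of elements $\sum(C_i,f_i)$ with $C_i\in\Sigma$. The reduction of each $C_i$ is an
integral member of $|L_Y|$, and hence the boundaries of these elements are
multiples of $L_Y$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
Assertion \eqref{main1} is Proposition \ref{boundary}. It implies that
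$\partial(I_p)$ has dimension $\rho-1$. Together with Proposition \ref{exp}, this
gives
$$
\dim I_p\geq\dim H^1_e(K,V_p)+\rho-1 .
$$
By Proposition \ref{upper} we obtain $I_p=N_p=H^1_g(K,V_p)$. Since
$H^1_g(K,\Q_p(1))=H^1(K,\Q_p(1))$, this proves \eqref{main2}. As noted above,
\eqref{main1} and \eqref{main2} descend to the original field $K$. Over that field,
\eqref{main2} and Proposition \ref{upper} again give $I_p=N_p$. So
$\CH_0(X)\{p\}$ is finite by \eqref{criterion}, and there is no other torsion by
Lemma \ref{primetop}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{bloch}, it suffices to show that the torsion subgroup has finite
exponent. By a norm argument, this can be checked over a finite extension. The
first case follows.

In the second case, we may assume that $X$ has good reduction. As $p\ne2$, its
Kummer surface has a smooth projective model. Let $\iota$ be the action of $-1$
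on $\CH_0(X)$. Then $1+\iota$ factors through $\CH_0$ of the Kummer surface, whose
torsion is finite. In $\CH^2(X\times X)\ot\Q$, the correspondence $1-\iota$ is
twice the sum of the Chow--K\"unneth projectors of degrees $1$ and $3$. Up to a
Tate twist, each of these factors through the motive of a nonsingular
projective curve $C$ (\cite{Sc} \S\S4--5). Hence a nonzero multiple of $1-\iota$
acts on $\CH_0(X)$ through Chow groups of $C$, which have finite torsion. Writing
$2=(1+\iota)+(1-\iota)$, we obtain the assertion.
\end{proof}

\subsection{}
We close with the case which our argument does not cover. Theorem \ref{approx}
holds for all K3 surfaces over $K$. Good reduction was used in the upper bounds of
\S2, and in \S4 to show that the classes of loops attain these bounds.

\begin{problem}
Let $X$ be a K3 surface over $K$ with arbitrary reduction. Do the classes of loops
in diagrams of rigid curves span $N_\ell$ for every $\ell$, if $L$ is sufficiently
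ample?
\end{problem}

By Theorem \ref{approx} and \eqref{criterion}, an affirmative answer would imply
that $\CH_0(X)\{\ell\}$ is finite for every $\ell$.

\end{document}
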